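# The isometries of Wasserstein spaces over proper metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all isometries $\mathcal W_p(X)\to\mathcal W_p(Y)$ for arbitrary proper metric spaces $X,Y$ and every $1\le p<\infty$. Up to push-forward by an isometry $X\to Y$, the only non-trivial ones are the flip of an interval, Kloeckner's exotic isometries of the line, and rotations about the barycentre in a Euclidean factor. In particular $\mathcal W_p(X)$ determines $X$, and for compact $X$ it is isometrically rigid unless $(X,d^p)$ is an interval.

## 1. Introduction

A metric space is *proper* if its closed balls are compact. Let $\mathcal W_p(X)$ be the space of Borel probability measures on $X$ with finite $p$-th moment, with the Wasserstein distance $W_p$. We write
$$c=d^p,\qquad C=W_p^p .$$
Isometries are surjective. An isometry between Wasserstein spaces is *trivial* if it is the push-forward $\psi_\#$ by an isometry $\psi$ of the base spaces. The space $\mathcal W_p(X)$ is *rigid* if all its self-isometries are trivial.

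Three kinds of non-trivial isometries are known.

**(I) The flip** [10]. Suppose $(X,c)$ is a non-degenerate compact interval, with $c(s,t)=|s-t|$. Rescale it to $[0,1]$. The map $j$ that replaces the distribution function of a measure by its generalised inverse is an involutive isometry, and $j\delta_s=s\delta_0+(1-s)\delta_1$.

**(II) Rotations** [13, 8]. Suppose $X=\mathbb R^n\times Z$ with $n\ge1$ and
$$c\big((h,z),(h',z')\big)=|h-h'|^2+c_Z(z,z').\tag{1}$$
For $R\in O(n)$, let $\Theta_R\mu$ be the image of $\mu$ under $(h,z)\mapsto(m+R(h-m),z)$, where $m=\int h\,d\mu$. Then $\Theta_R$ is an isometry.

**(III) The exotic isometries of the line** [13]. Suppose $X=\mathbb R$ and $c(s,t)=|s-t|^2$. Kloeckner constructed a flow $(\Xi_t)_{t\in\mathbb R}$ of isometries fixing all Dirac masses. For $t\neq0$ and $a\ne 0$, $\Xi_t$ maps $\frac12(\delta_{-a}+\delta_a)$ to a two-point measure with unequal weights. The isometries of type (III) are the maps $\Theta_{\pm1}\circ\Xi_t$.

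We prove that there are no others.

**Theorem.** *Let $X,Y$ be proper metric spaces, $1\le p<\infty$, and $\Phi:\mathcal W_p(X)\to\mathcal W_p(Y)$ an isometry. Then there is an isometry $\psi:X\to Y$ such that $\psi_\#^{-1}\circ\Phi$ is the identity or is of type* (I), (II) *or* (III).

**Corollary.** *Let $X,Y$ be proper and $1\le p<\infty$.*

1. *$\mathcal W_p(X)$ and $\mathcal W_p(Y)$ are isometric if and only if $X$ and $Y$ are.*
2. *$\mathcal W_p(X)$ is rigid if and only if $(X,d^p)$ is not a non-degenerate compact interval and has no splitting* (1).
3. *If $X$ is compact, or if $p<2$, the interval is the only exception to rigidity.*
4. *If $X$ is geodesic, the only exceptions are $p=1$ with $X$ a compact interval, and $p=2$ with $X$ a metric product $\mathbb R\times Z$.*

*Proof.* The maps $j$ and $\Theta_{-I}$ are non-trivial, so the Theorem gives 1 and 2. Given (1), the triangle inequality in $\mathbb R^n\times\{z\}$ forces $p\ge2$. A midpoint of $(0,z)$ and $(h,z)$, $h\neq 0$, can exist only if $p\le2$. Finally, $|s-t|^{1/p}$ is geodesic only for $p=1$. ∎

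Kloeckner [13] asked which spaces admit isometries that do not preserve Dirac masses. He also asked which admit *exotic* isometries, meaning that some $\Phi\mu$ is not the image of $\mu$ under an isometry of $X$. Among proper spaces the answers are the interval (I), and the interval (I) and the line (III), respectively. For $p=2$, the line is thus the only locally compact Hadamard space with exotic isometries.

### Previous results

The strongest general results we know are the following.

- Lenze [14] determined the isometry group and proved statement 1 for $p=2$ and complete connected Riemannian manifolds.
- Balogh, Ströher, Titkos and Virosztek [4] proved rigidity and statement 1, for every $p$, for a *generic* compact metric space. They record the general form of statement 1 as open.
- Ströher [17] proved rigidity for compact subsets of $\mathbb R$ when $p>1$ is not an even integer, and for all $p>1$ when the interior is empty.

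Earlier work treats Euclidean and Hilbert spaces [13, 10, 11], negatively curved Hadamard spaces [6], compact rank-one symmetric spaces [16], graphs [12], the case $p=1$ under a strict triangle inequality [11], and various special spaces [2, 5, 8]. Our starting point is the paper of Gehér, Hrušková, Titkos and Virosztek [9]. They prove rigidity for chordal spheres when $p=2$ and for the chordal circle when $p<2$, and they expect it for all $p$.

Our theorem assumes no smoothness, curvature bound, geodesics or genericity. For every $p$ it covers all compact metric spaces, complete Riemannian manifolds, finite-dimensional normed and Alexandrov spaces, Carnot groups, and all their closed subsets. We do not treat non-proper spaces.

**A conflicting statement.** Theorem 1.1 of the preprint [3] asserts that $[0,1]\times Z$ with $c=|t-t'|+c_Z$, for perfect $Z$, admits a mass-splitting isometry, namely the fibrewise flip. That map is not an isometry. Take $z\ne z'$ and $\kappa=c_Z(z,z')$. The cost between $\frac12(\delta_{(0,z)}+\delta_{(1,z')})$ and $\delta_{(1/2,z)}$ is $(1+\kappa)/2$. Their images are $\frac12(\delta_{(1,z)}+\delta_{(0,z')})$ and $\frac12(\delta_{(0,z)}+\delta_{(1,z)})$, at cost $\kappa/2$. The proof in [3] establishes an inequality for measures with at most one atom per fibre and then applies it to their images, which need not have this form.

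### Method

An isometry puts two convex structures on one space, and $C$ is jointly convex for both. This forces many common Dirac masses (§2). The functions that are linear for both structures form a vector space closed under infimal convolution with $c$ (§4). We then prove a theorem of Stone–Weierstrass type: this space detects every finite set, unless there is a Euclidean factor (§§5–6).

### Results used

We use the following standard facts [18, 1].

**(T1)** Optimal plans exist and have $c$-cyclically monotone support. A probability measure with bounded density with respect to an optimal plan is optimal between its own marginals. Empirical measures converge almost surely in $W_p$.

**(T2)** $C$ is jointly convex. The product coupling gives $C(\nu,\mu)\le\int C(\delta_z,\mu)\,d\nu(z)$. Equality holds exactly when $c(z,\cdot)-c(z',\cdot)$ is constant on $\operatorname{supp}\mu$ for all $z,z'\in\operatorname{supp}\nu$.

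**(T3)** If $q$ is the non-increasing rearrangement of $c(z,\cdot)-c(z',\cdot)$ under $\mu$, then
$$C\big((1-t)\delta_z+t\delta_{z'},\mu\big)=C(\delta_z,\mu)-\int_0^tq(s)\,ds .$$

**(T4)** The geodesics of $\mathcal W_2(\mathbb R^n)$ are the displacement interpolations of optimal plans, and they do not branch. Quantile functions identify $\mathcal W_2(\mathbb R)$ with a convex subset of $L^2(0,1)$.

We also use three published theorems.

**(K)** (Kloeckner [13].) The isometries of $\mathcal W_2(\mathbb R^n)$ fixing all Dirac masses are the $\Theta_R$ if $n\ge2$, and the $\Theta_{\pm1}\circ\Xi_t$ if $n=1$.

**(M)** (Mankiewicz [15].) An isometry between connected open subsets of real normed spaces is affine.

**(CDH)** (Chatterji–Druţu–Haglund [7, §5].) Call a metric space *median* if for any three points exactly one point lies metrically between each two of them. Every median space is isometric to a family of measurable sets in a measure space, the distance being the measure of the symmetric difference.

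## 2. Common Dirac masses

Use $\Phi$ to identify $\mathcal W_p(X)$ and $\mathcal W_p(Y)$ with a single space $P$. An element $\mu\in P$ is represented by a measure $\mu^X$ on $X$ and a measure $\mu^Y$ on $Y$. We can therefore form both $X$-mixtures and $Y$-mixtures in $P$.

Identify points with Dirac masses. Then $X$ and $Y$ are closed subsets of $P$, on which $C$ restricts to $c$. Put
$$E=X\cap Y .$$
Call $A:P\to\mathbb R$ *$X$-linear* if $A(\mu)=\int A\,d\mu^X$ for all $\mu$. For example, $C(x,\cdot)$ is $X$-linear when $x\in X$. All definitions and statements have symmetric versions with $X$ and $Y$ exchanged.

**Lemma 2.1.** *Let $x\in X$, and let $g:Y\to[-1,1]$ be Borel with $\int g\,dx^Y=0$. For $|r|\le1$ define $\nu_r\in P$ by $\nu_r^Y=(1+rg)\,x^Y$. Let $D^-(\mu)\le D^+(\mu)$ be the one-sided derivatives at $0$ of the convex function $r\mapsto C(\nu_r,\mu)$. Then $D^+$ and $D^-$ are $X$-linear.*

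*Proof.* As $r\downarrow0$, the continuous functions $(C(\nu_r,\cdot)-C(x,\cdot))/r$ decrease to $D^+$. So $D^+$ is upper semicontinuous and convex under $X$-mixtures. It lies between the difference quotients at $r=\pm1$, so it is integrable, and (T2) gives $D^+(\mu)\le\int D^+d\mu^X$. Similarly, $D^-$ is concave under $X$-mixtures.

We claim that every $\mu$ is the limit, as $\varepsilon\downarrow0$, of elements $\mu^\varepsilon$ with
$$D^-(\mu^\varepsilon)\ge D^+(\mu).\tag{2}$$
Let $\pi$ be an optimal plan from $\nu_\varepsilon^Y$ to $\mu^Y$. For $|s|<1$ put
$$d\pi_s(a,b)=\frac{1+sg(a)}{1+\varepsilon g(a)}\,d\pi(a,b).$$
By (T1), this is an optimal plan from $\nu_s^Y$ to a measure $\mu_s^Y$ that depends affinely on $s$. We have $\mu_\varepsilon=\mu$.

The function $\varphi(r,s)=C(\nu_r,\mu_s)$ is convex, and it is affine on the diagonal. An affine function supporting $\varphi$ at $(0,0)$ therefore touches it along the whole diagonal. Let $\lambda$ be its slope in $r$. Contact at $(\varepsilon,\varepsilon)$ gives $D^+(\mu_\varepsilon)\le\lambda$. Contact at $(-\varepsilon,-\varepsilon)$ gives $\lambda\le D^-(\mu_{-\varepsilon})$. So $\mu^\varepsilon=\mu_{-\varepsilon}$ satisfies (2). Its $Y$-measure has density $1+O(\varepsilon)$ with respect to $\mu^Y$, so $\mu^\varepsilon\to\mu$.

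For finite $X$-mixtures of points $u_i\in X$ it follows that
$$D^+\Big(\sum t_iu_i\Big)\ge\limsup_{\varepsilon\downarrow0}D^-\Big(\sum t_iu_i^\varepsilon\Big)\ge\sum t_iD^+(u_i).$$
Apply this to the empirical measures of $\mu^X$. Upper semicontinuity and the law of large numbers give $D^+(\mu)\ge\int D^+d\mu^X$. For $D^-$, replace $g$ by $-g$. ∎

**Proposition 2.2.** *For all $x\in X$ and $y\in Y$, the measures $x^Y$ and $y^X$ are supported in $E$. In particular $E\ne\emptyset$.*

*Proof.* Fix $y_0\in Y$. Let $u,u'\in X$, and let $\rho$ be their $Y$-mixture with equal weights. Then
$$C(y_0,\rho)\le\int C(x,\rho)\,dy_0^X(x)\le\int\frac{c(x,u)+c(x,u')}2\,dy_0^X(x)=\frac{C(y_0,u)+C(y_0,u')}2=C(y_0,\rho).$$
By continuity, every $x\in\operatorname{supp}y_0^X$ satisfies $2C(x,\rho)=c(x,u)+c(x,u')$.

Fix such an $x$ and take any $g$ as in Lemma 2.1. Joint convexity under $Y$-mixtures gives
$$c(x,u)+c(x,u')=2C(x,\rho)\le C(\nu_r,u)+C(\nu_{-r},u').$$
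Hence $D^+(u)\ge D^-(u')$ for all $u,u'\in X$. By Lemma 2.1, $D^+(\mu)\ge D^-(\mu')$ for all $\mu,\mu'\in P$.

For $y\in Y$ we have $D^+(y)=D^-(y)=\int c(\cdot,y)g\,dx^Y$. This integral is therefore independent of $y$. Since $g$ is arbitrary, $c(\cdot,y)-c(\cdot,y')$ is constant on $\operatorname{supp}x^Y$ for all $y,y'\in Y$. Taking $y,y'$ in that support gives $c(y,y')=0$. So $x^Y$ is a Dirac mass, that is, $x\in E$. ∎

For $z,z'\in E$, the function
$$f_{z,z'}=C(z,\cdot)-C(z',\cdot)$$
is both $X$-linear and $Y$-linear. It separates $z$ from $z'$ when $z\neq z'$. Let $V_Y$ be the span of the $f_{z,z'}$ with $z,z'\in\operatorname{supp}y^X$ for some $y\in Y$. Define $V_X$ symmetrically. For $y\in Y$ put
$$G_y(\mu)=\int C(z,\mu)\,dy^X(z)-C(y,\mu).$$
This is a version of the test for orthogonal supports used in [13, 9].

**Lemma 2.3.** *(a) $G_y$ is non-negative, continuous and $Y$-linear. It vanishes at $\mu$ exactly when $f_{z,z'}$ is constant on $\operatorname{supp}\mu^X$ for all $z,z'\in\operatorname{supp}y^X$.*

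*(b) $\mu^Y(E)=1$ if and only if every $f\in V_Y$ is constant on $\operatorname{supp}\mu^X$.*

*Proof.* Part (a) follows from (T2) and Proposition 2.2. Each $G_y$ vanishes on $E$, while $G_y(y)>0$ if $y\notin E$. So $\mu^Y(E)=1$ exactly when $G_y(\mu)=\int G_y\,d\mu^Y$ vanishes for all $y$. This gives (b). ∎

## 3. Finitely many common Dirac masses

**Proposition 3.1.** *If $E$ is finite, then either $\Phi$ is trivial, or $|E|=2$ and $\Phi$ is the flip up to a trivial isometry.*

*Proof.* **Step 1.** Let $S$ be a finite metric space. Near a probability measure of full support on $S$, we have $C(\alpha,\beta)=\|\alpha-\beta\|$ for the norm
$$\|\xi\|=\min\Big\{\sum_{a\ne b}c(a,b)\pi_{ab}\ :\ \pi_{ab}\ge0,\ \sum_{a\ne b}\pi_{ab}(\delta_a-\delta_b)=\xi\Big\}.$$
Indeed, when $\xi=\alpha-\beta$ is small, a minimiser has small mass. It can then be completed to a coupling by adding mass on the diagonal.

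Let $\mathrm{ev}:P\to V_Y^*$ be the evaluation map. By Lemma 2.3(b), for $v\in V_Y^*$,
$$K_v:=\{\mu:\mu^Y(E)=1,\ \mathrm{ev}(\mu)=v\}=\{\mu:\mu^X(X_v)=1\},\qquad X_v=X\cap\mathrm{ev}^{-1}(v).$$
Under $Y$-mixtures, $K_v$ is a polytope. By invariance of domain, $X_v$ is finite, so $K_v$ is a simplex under $X$-mixtures, and the two relative interiors coincide.

In each description, relative interior points have maximal support, so $C$ is locally given by a norm there. By (M), the identity between the two descriptions is locally affine on the interior, hence affine on $K_v$. In particular, the extreme points of the polytope $K_v$ belong to $X$.

If $Y=E$, then $V_Y=0$ and $K_0=P$, so $\Phi$ is trivial. Assume from now on that $Y\ne E$.

**Step 2.** Suppose $V_Y$ separates $z,z'\in E$. A $Y$-mixture of $z$ and $z'$ is the only element of its polytope $K_v$ whose $Y$-measure is supported in $\{z,z'\}$. It is therefore extreme. So the $Y$-segment from $z$ to $z'$ lies in $X$, and $f_{z,z'}\in V_X$.

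Since $Y\ne E$, some pair in $E$ is separated by $V_Y$. The separated pairs then form a connected graph on $E$. As $f_{z,z''}=f_{z,z'}+f_{z',z''}$, the space $V_X$ contains every $f_{z,z'}$. By the symmetric argument, all $X$-segments between points of $E$ lie in $Y$. Then $V_Y$ separates all pairs, so all $Y$-segments between points of $E$ lie in $X$.

**Step 3.** Let $z_0,z_1$ realise the diameter of $E$, and put $f=f_{z_0,z_1}$. Let $\sigma_t\in Y$ and $\rho_t\in X$ be the $X$-mixture and the $Y$-mixture of $z_0,z_1$ with weights $1-t,t$.

Suppose $E$ has a third point $z_2$. Then $f(z_0)<f(z_2)<f(z_1)$, so $f(\rho_\tau)=f(z_2)$ for some $\tau\in(0,1)$. Define $\mu$ by
$$\mu^X=(1-\varepsilon)\delta_{z_2}+\varepsilon\delta_{\rho_\tau}.$$
Then $G_{\sigma_{1/2}}(\mu)=0$. By Lemma 2.3(a), for $\mu^Y$-almost every $y$ the function $f$ is constant on $\operatorname{supp}y^X$. Hence $f(y)\in f(E)$ for $\mu^Y$-almost every $y$.

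On the other hand, each $C(\rho_t,\cdot)$ is $X$-linear. By (T3), the rearrangement of $f$ under $\mu^Y$ is therefore affine under $X$-mixtures. So it equals $(1-\varepsilon)f(z_2)+\varepsilon f(z_1)$ on $(0,\tau)$. For suitable $\varepsilon$ this is not in the finite set $f(E)$, a contradiction.

Thus $E=\{z_0,z_1\}$, and Proposition 2.2 gives $X=\{\rho_t\}$ and $Y=\{\sigma_t\}$. Rescale, and identify both with $[0,1]$ by $\rho_t\mapsto t$ and $\sigma_t\mapsto1-t$. Then $\Phi\circ j$ fixes all Dirac masses. A measure $\alpha$ on $[0,1]$ is determined by the function $s\mapsto\int|s-t|\,d\alpha(t)$. Hence $\Phi=j$. ∎

## 4. Functions linear for both structures

Fix $o\in E$. For $\mu\in P$ define two probability measures on $E$:
$$N\mu=\int x^Y\,d\mu^X(x),\qquad M\mu=\int y^X\,d\mu^Y(y).$$
For $z\in E$, the integral of $c(z,\cdot)$ against either of them is $C(z,\mu)$.

Let $\mathcal A$ be the vector space of continuous functions $a:E\to\mathbb R$ with $|a|=O(1+c(o,\cdot))$ such that
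$$\int a\,dN\mu=\int a\,dM\mu\qquad\text{for all }\mu\in P.$$
It contains the constants and all $c(z,\cdot)$, $z\in E$. It also contains every continuous pointwise limit of a sequence in $\mathcal A$ with a common growth bound.

Call a function $a$ *tame* if $a+\varepsilon c(o,\cdot)$ is bounded below for every $\varepsilon>0$. Call it *small* if both $a$ and $-a$ are tame. The functions $f_{z,z'}$ are small, being $O(1+d(o,\cdot)^{p-1})$.

For a non-empty closed $F\subset E$ and a continuous tame $a$ on $F$, put
$$Q_Fa(u)=\min_{\gamma\in F}\,[c(u,\gamma)+a(\gamma)],\qquad c(F,\cdot)=Q_F0 .$$
The minimisers satisfy $d(o,\gamma)=O(1+d(o,u))$. Consequently $Q_Fa$ is continuous and is $O(1+c(o,\cdot))$. Moreover,
$$a\text{ small}\ \Longrightarrow\ Q_Fa-c(F,\cdot)\text{ small},\tag{3}$$
because this difference lies between the values of $a$ at minimisers of the two problems.

A **face** is a non-empty zero set of a non-negative element of $\mathcal A$. Points and $E$ itself are faces. For a face $F$, the conditions $N\mu(F)=1$ and $M\mu(F)=1$ are equivalent. They define the set
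$$P_F=\mathcal W_p(X_F)=\mathcal W_p(Y_F),\qquad X_F=\{x:x^Y(F)=1\},\quad Y_F=\{y:y^X(F)=1\}.$$
The spaces $X_F,Y_F$ are proper, and $X_F\cap Y_F=F$. So §§2–3 apply to this restriction of $\Phi$, which we call $\Phi_F$.

**Lemma 4.1.** *Let $F$ be a face. Let $a$ be continuous, tame and $O(1+c(o,\cdot))$ on $F$, with $\int a\,dN\nu=\int a\,dM\nu$ for all $\nu\in P_F$. Then $Q_Fa\in\mathcal A$.*

*Proof.* Write $A(\nu)$ for the common value of the integrals. The function $A$ is both $X$-linear and $Y$-linear on $P_F$, and it is continuous and tame on $X_F$ and $Y_F$. Define
$$B(\mu)=\inf_{\nu\in P_F}[C(\mu,\nu)+A(\nu)],\qquad b(u)=\min_{x\in X_F}[c(u,x)+A(x)]\quad(u\in X).$$
Integration against an optimal plan gives $B(\mu)\ge\int b\,d\mu^X$. For the converse, take a Borel selection $T$ of minimisers for $b$. Tameness gives $d(o,Tu)=O(1+d(o,u))$, so $\nu^X=T_\#\mu^X$ defines an element of $P_F$. This element gives equality.

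Thus $B$ is $X$-linear, and by symmetry it is $Y$-linear. Hence $\int B\,dN\mu=B(\mu)=\int B\,dM\mu$. Finally, for $z\in E$,
$$C(z,\nu)+A(\nu)=\int\big(c(z,\cdot)+a\big)\,dN\nu ,$$
so $B(z)=Q_Fa(z)$. ∎

For a compact face $F$, let $\mathcal A_F$ be the uniform closure of $\mathcal A|_F$. Call a two-point face an **edge**.

**Lemma 4.2.**

*(a) Let $F$ be a face. Suppose that $a\in\mathcal A$ is tame, or that $F$ is compact and $a\in\mathcal A_F$. Then $Q_Fa\in\mathcal A$, and the set of minimisers of $a$ on $F$, if non-empty, is a face.*

*(b) A non-empty intersection of faces is a face.*

*(c) If $\{z,z'\}$ is an edge, then $\chi\circ f_{z,z'}\in\mathcal A$ for every continuous piecewise affine $\chi$ with finitely many pieces. Consequently, if $J$ is the smallest face containing a finite set $S$, then $f_{z,z'}(J)=f_{z,z'}(S)$.*

*(d) Every non-empty subset of a finite face is a face.*

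*Proof.* (a) For tame $a\in\mathcal A$, use Lemma 4.1. If $F$ is compact and $a\in\mathcal A$, then $a+Kc(F,\cdot)$ is tame for large $K$ and equals $a$ on $F$. Since $Q_F$ does not increase uniform distances, we can pass to $\mathcal A_F$. The set of minimisers is the zero set of $Q_F(a-\min_Fa)\ge0$.

(b) By separability we may assume that the family $(F_i)$ is countable. Use $\sum2^{-i}c(F_i,\cdot)$.

(c) Every function on $F=\{z,z'\}$ lies in $\mathcal A_F$. So for each $r\in\mathbb R$, $\mathcal A$ contains
$$\min\{c(z,\cdot),\,c(z',\cdot)+r\}=c(z,\cdot)-(f_{z,z'}-r)^+ .$$
Take linear combinations. For the last claim, let $\chi$ be the distance to $f_{z,z'}(S)$.

(d) Let $F$ be a finite face. Then $N=M$ on $P_F$. This follows from Proposition 3.1 if $|F|\ne2$, and by integrating $c(z,\cdot)$ if $|F|=2$. Apply Lemma 4.1 to the indicator of the complement of the subset. ∎

## 5. Compact faces

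**Lemma 5.1.** *Two distinct points that realise the diameter of a compact face form an edge.*

*Proof.* Call the points $x_0,x_1$, and let $F$ be the smallest face containing them. Rescale so that $c(x_0,x_1)=1$. Then $c\le1$ on $F\times F$. All points in this proof range over $F$. By Lemma 4.2(a) and minimality,
$$a\in\mathcal A_F,\quad a\ge0,\quad a(x_0)=a(x_1)=0\quad\Longrightarrow\quad a=0.\tag{4}$$
We use (4) to show that $F$ is a Boolean algebra.

**Step 1: $c$ is a metric on $F$.** For $i=0,1$, the function
$$u\mapsto\max_\gamma\,[c(x_i,\gamma)-c(u,\gamma)]-c(x_i,u)$$
belongs to $\mathcal A_F$ by Lemma 4.2(a). It is non-negative and vanishes at $x_0$ and $x_1$. By (4), $c(x_i,\gamma)\le c(x_i,u)+c(u,\gamma)$ for all $u,\gamma$. For fixed $\gamma$ we can now apply (4) to
$$w\mapsto c(w,\gamma)-\min_u\,[c(w,u)+c(u,\gamma)].$$
This gives the triangle inequality. One more application of (4) gives
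$$c(x_0,\cdot)+c(x_1,\cdot)=1\quad\text{on }F.\tag{5}$$

**Step 2: $(F,c)$ is median.** For $e=0$ or $e=\pm c(z,\cdot)$, put
$$m_e(u_1,u_2,u_3)=\min_\gamma\Big[\sum_ic(u_i,\gamma)+e(\gamma)\Big].$$
This belongs to $\mathcal A_F$ in each variable separately. Since $e$ is $1$-Lipschitz for $c$, we have $m_e(u,u,u')=c(u,u')+e(u)$. So the non-negative functions
$$m_0-\tfrac12\sum_{i<k}c(u_i,u_k)\qquad\text{and}\qquad2m_0-m_e-m_{-e}$$
vanish on $\{x_0,x_1\}^3$. Applying (4) in one variable at a time, they vanish on $F^3$.

The first identity says that medians exist. If $\gamma,\gamma'$ are medians of the same triple, then $m_e\le m_0+e(\gamma)$ and $m_{-e}\le m_0-e(\gamma')$. The second identity gives $e(\gamma')\le e(\gamma)$. Taking $e=c(\gamma,\cdot)$ yields $\gamma'=\gamma$.

**Step 3: $F$ is a Boolean algebra.** By (CDH), regard the points of $F$ as measurable sets modulo null sets, with $c(u,u')=|u\triangle u'|$. After taking symmetric differences with $x_0$, we have $x_0=\emptyset$. By (5), all the sets lie in the probability space $\Omega=x_1$. The medians of $(\emptyset,u,u')$ and $(\Omega,u,u')$ must be $u\cap u'$ and $u\cup u'$. So $F$ is a lattice of sets.

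Let $\mathcal H\subset L^2(\Omega)$ be the closed span of the indicators $1_\gamma$, $\gamma\in F$. For $g\in\mathcal H$, the function $a_g(\gamma)=\int_\gamma g$ lies in $\mathcal A_F$, because
$$2|\beta\cap\gamma|=c(x_0,\beta)+c(x_0,\gamma)-c(\beta,\gamma).$$
Let $\mathcal K\subset\mathcal H$ be the closed convex cone generated by $-1$ and all $1_\gamma$. If $g\in\mathcal H$ has non-negative inner product with every element of $\mathcal K$, then $a_g\ge0$ and $a_g(x_0)=a_g(x_1)=0$. By (4), $g=0$. The Hahn–Banach theorem gives $\mathcal K=\mathcal H$.

So for $u\in F$, the function $-1_u$ is an $L^2$-limit of finite sums $\varphi=\lambda_0+\sum_{i\ge1}\lambda_i1_{\gamma_i}$ with $\lambda_i\ge0$ for $i\ge1$. Each set $\{\varphi>-\frac12\}$ is a union of intersections of the $\gamma_i$, or is $\emptyset$ or $\Omega$, so it lies in $F$. These sets converge to $\Omega\setminus u$. Hence $\Omega\setminus u\in F$.

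**Step 4.** Every non-empty $u\in F$ contains an atom of $F$. Otherwise, repeated halving would give infinitely many elements at mutual distance $|u|/2$, contradicting compactness.

Suppose $F\ne\{\emptyset,\Omega\}$. Then there are distinct atoms $\alpha,\beta$. The set $I=\{\emptyset,\alpha,\beta,\alpha\cup\beta\}$ consists of the minimisers of $c(\emptyset,\cdot)+c(\alpha\cup\beta,\cdot)$ on $F$, so it is a face. By Lemma 4.2(d), so is $I'=\{\emptyset,\alpha\cup\beta\}$. The function $c(I',\cdot)-c(I,\cdot)\in\mathcal A$ is non-negative, vanishes at $\emptyset$ and $\Omega$, and is positive at $\alpha$. This contradicts (4). ∎

**Proposition 5.2.** *Every non-empty finite subset $S$ of a compact face is a face.*

*Proof.* We use induction on $|S|$, and may assume $|S|\ge2$. Let $J$ be the smallest face containing $S$, and let $x_0,x_1$ realise its diameter. They form an edge by Lemma 5.1. So $f=f_{x_0,x_1}$ satisfies $f(J)=f(S)$.

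On $J$, the function $f$ attains its maximum only at $x_1$. Hence $x_1\in S$, and by Lemma 4.2(c) the indicator $1_{\{x_1\}}$ belongs to $\mathcal A_J$. By induction $S'=S\setminus\{x_1\}$ is a face. The function
$$c(S',\cdot)-c(S',x_1)\,1_{\{x_1\}}\in\mathcal A_J$$
is non-negative and has zero set $S$. ∎

For compact $X$, the Theorem already follows from Proposition 5.2 and Lemma 7.1 below.

## 6. The Euclidean factor

Let $\mathcal E$ be the set of functions $f_{z,z'}$ with $\{z,z'\}$ an edge. A **leaf** is a maximal subset of $E$ on which every $f\in\mathcal E$ is constant. Leaves are faces, by Lemma 4.2(b) and (c).

A leaf contains no edge. By Proposition 5.2, every compact face in a leaf is a point. Hence *a function in $\mathcal A$ with bounded sublevel sets has exactly one minimiser on each leaf*.

The next proof adapts a fixed-point argument from the theory of Chebyshev sets; see [19].

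**Lemma 6.1.** *Let $L$ be a leaf, $y\in L$, and $a\in\mathcal A$ tame. If $y$ minimises $a+Kc(y,\cdot)$ on $L$ for some $K\ge0$, then $y$ minimises $a$ on $L$. If in addition $a$ is small, then $a$ is constant on $L$.*

*Proof.* Take $K$ minimal and suppose $K>0$. Put $b=a+Kc(y,\cdot)$, and let $B$ be the closed unit ball about $y$ in $L$. Since $y$ is the only minimiser of $b$ on $L$ and $a$ is tame, there is $\eta>0$ with
$$b-b(y)\ge\eta\,(1+c(y,\cdot))\quad\text{on }L\setminus B.$$
For a probability measure $\theta$ on $B$, the function $c_\theta=\int c(\gamma,\cdot)\,d\theta(\gamma)$ lies in $\mathcal A$, and $0\le c_\theta\le2^p(1+c(y,\cdot))$.

Fix $0<r<2^{-p}\min(\eta,K)$. Then $b-rc_\theta$ has a unique minimiser $s(\theta)$ on $L$, and $s(\theta)\in B$. By uniqueness and compactness, $s$ is continuous for the weak topology. The Schauder–Tychonoff theorem gives a fixed point $\delta_\gamma$ of $\theta\mapsto\delta_{s(\theta)}$. So $\gamma$ minimises $b-rc(\gamma,\cdot)$. It then also minimises $b$, so $\gamma=y$. Thus $K$ can be replaced by $K-r$, a contradiction.

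Now let $a$ be small. Since $y$ minimises $a$ on $L$,
$$a(y)\le Q_La\le a(y)+c(y,\cdot)\quad\text{on }L.$$
By (3), $a'=c(L,\cdot)-Q_La$ is a small element of $\mathcal A$. The display shows that $y$ minimises $a'+c(y,\cdot)$ on $L$. By the first part, $y$ minimises $a'$ on $L$. So $Q_La=a(y)$ on $L$, which forces $a=a(y)$ on $L$. ∎

**Proposition 6.2.** *There is a splitting $E=\mathbb R^n\times Z$ as in* (1), *with $n\ge0$, whose leaves are the sets $\mathbb R^n\times\{z\}$. Each set $\{h\}\times Z$ is a face, and so is each of its non-empty finite subsets.*

*Proof.* On the finitely supported signed measures on $E$ of total mass zero, consider the symmetric form
$$\langle\xi,\eta\rangle=-\tfrac12\iint c\,d\xi\,d\eta .$$
Let $V$ be the quotient by its radical. The form on $V$ is non-degenerate but may be indefinite. Write $q(w)=\langle w,w\rangle$.

Identify $z\in E$ with the class of $\delta_z-\delta_o$. Then $E$ spans $V$ and $c(z,z')=q(z-z')$. Each $\langle w,\cdot\rangle$ restricts to a small element of $\mathcal A$.

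**Step 1: leaves are Euclidean affine subspaces.** Fix a leaf $L$ and $y\in L$. Given a small $a\in\mathcal A$, let $\gamma$ minimise
$$a+c(y,\cdot)=(a+f_{y,\gamma})+c(\gamma,\cdot)$$
on $L$. By Lemma 6.1, $a+f_{y,\gamma}$ is constant on $L$. That is,
$$a=-2\langle\gamma-y,\cdot\rangle+\text{const}\quad\text{on }L.\tag{6}$$
Let $V_L=\operatorname{span}(L-y)$, and let $\bar V_L$ be its quotient by the radical of the restricted form. Applying (6) to $a=-2\langle w,\cdot\rangle$ for $w\in V_L$ shows that $\gamma\mapsto[\gamma-y]$ maps $L$ onto $\bar V_L$. Since $c>0$ off the diagonal, this map is bijective and the form on $\bar V_L$ is positive definite. Since $L$ is locally compact, $\bar V_L$ is finite-dimensional.

By (6), all small elements of $\mathcal A$ are affine in these coordinates on $L$. This applies to $\langle w,\cdot\rangle$ for every $w\in V$. By non-degeneracy, the inclusion $L\subset V$ is affine in these coordinates. So $L=y+H$ for a finite-dimensional positive definite subspace $H\subset V$.

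**Step 2: $E+H=E$.** For $w\in V$ put $\Gamma(w)=\min_{\gamma\in E}q(w-\gamma)$. The function
$$u\mapsto\Gamma(u+w)=q(w)+2\langle w,u\rangle+Q_E(-2\langle w,\cdot\rangle)(u)$$
is a small element of $\mathcal A$, so it is affine on $L$. Fix $h\in H$. It follows that there is a function $\ell$ on $V$ with
$$\Gamma(w+sh)=\Gamma(w)+s\,\ell(w)\qquad(w\in V,\ s\in\mathbb R).$$

The function $q-\Gamma$ is a maximum of affine functions, so it is convex. Evaluating it at $w+sh$ shows that $q-\Gamma-s\ell$ is convex for every real $s$. Hence $\ell$ is affine. For $z\in E$ we have $\Gamma(z)=0$ and $\Gamma(z+sh)\le s^2q(h)$, so $\ell(z)=0$. Therefore $\ell=0$, and $\Gamma$ is $H$-invariant.

Let $z\in E$. Since $\Gamma(z+h)=0$, there is $\gamma\in E$ such that $v=z+h-\gamma$ has $q(v)=0$. For every $w\in V$,
$$\Gamma(z+\varepsilon w)=\Gamma(z+h+\varepsilon w)\le q(v+\varepsilon w)=2\varepsilon\langle v,w\rangle+O(\varepsilon^2).$$
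On the other hand, the minimisers $\gamma_\varepsilon$ for $\Gamma(z+\varepsilon w)$ tend to $z$ as $\varepsilon\to0$. So
$$\Gamma(z+\varepsilon w)\ge2\varepsilon\langle w,z-\gamma_\varepsilon\rangle+\varepsilon^2q(w)=o(\varepsilon).$$
Using both signs of $\varepsilon$, we get $\langle v,w\rangle=0$ for all $w$. Thus $v=0$ and $z+h\in E$.

**Step 3: the splitting.** Each $f\in\mathcal E$ is affine on $V$ and constant on $y+H$. So $z+H$ lies in the leaf of $z$, for every $z\in E$. Exchanging the roles of the two leaves shows that all leaves have direction $H$.

Since $V=H\oplus H^\perp$, we obtain (1) with $H\cong\mathbb R^n$ and $Z=E\cap H^\perp$. The function $c((h,z),\cdot)-c(H\times\{z\},\cdot)$ belongs to $\mathcal A$ and equals $|h'-h|^2$ at $(h',z')$. So $\{h\}\times Z$ is a face. Its points lie in different leaves, so $\mathcal E$ separates them.

**Step 4: pairs.** We first record a crossing property: *if a face $U$ is partitioned into two non-empty closed sets, then some edge joins them*. Choose $u',u''$ in the two parts. For $r\in[0,1]$, the minimisers of $(1-r)c(u',\cdot)+rc(u'',\cdot)$ on $U$ form a compact face $U_r$, and these faces lie in a fixed ball. The set of $r$ for which $U_r$ meets a given part is closed and non-empty. So some $U_r$ meets both parts, and Proposition 5.2 gives the edge.

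Let $x\ne x'$ lie in $\{h\}\times Z$, and let $J$ be the smallest face containing them. On $J$, each $f\in\mathcal E$ takes only the values $f(x)$ and $f(x')$. So any edge $\{y,y'\}\subset J$ can be labelled so that $w=y'-y$ satisfies $\langle w,y-x\rangle=0=\langle w,x'-y'\rangle$. It follows that
$$c(y,y')=\langle y'-y,x'-x\rangle,\qquad\langle y-x,x'-y\rangle=\langle y'-x,x'-y'\rangle.\tag{7}$$

Fix $u\in J$. Since $\langle\cdot,x'-x\rangle$ is small, the first identity gives $R>1$ with the following property: an edge in $J$ with one end within distance $1$ of $u$ has its other end within distance $R$ of $u$.

Finitely many functions in $\mathcal E$ separate $u$ from the compact set $\{\gamma\in J:1\le d(u,\gamma)\le R\}$. Let $U$ be the subset of $J$ where these functions take the same values as at $u$. It is a face, and it is open in $J$. By the crossing property, $U$ lies in the unit ball about $u$. By Proposition 5.2, any two points of $U$ form an edge.

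Thus the classes of the relation "joined by a finite chain of edges in $J$" are open in $J$. By the crossing property there is only one class. The second identity in (7) now gives $\langle u-x,x'-u\rangle=0$ for all $u\in J$, that is,
$$c(x,u)+c(u,x')=c(x,x').$$
So $J$ is compact, and $\{x,x'\}$ is an edge by Proposition 5.2.

**Step 5: finite sets.** Let $S\subset\{h\}\times Z$ be finite, let $x\in S$, and let $J$ be the smallest face containing $S$. For $u\in J\setminus\{x\}$, the pair $\{x,u\}$ is an edge. By Lemma 4.2(c), $c(x,u)=\langle u-x,s-x\rangle$ for some $s\in S$. The right side is a small function of $u$. So $J$ is compact, and Proposition 5.2 applies. ∎

## 7. Proof of the Theorem

**Lemma 7.1.** *Let $F$ be a face whose non-empty finite subsets are all faces. Then $\Phi_F$ is trivial, or $|F|=2$ and $\Phi_F$ is the flip up to a trivial isometry.*

*Proof.* If $|F|\le2$, use Proposition 3.1. Otherwise, every finitely supported probability measure $\alpha$ on $F$ lives on a finite face with at least three points. By Proposition 3.1, the element of $P$ with $X$-measure $\alpha$ also has $Y$-measure $\alpha$. By density this holds for all $\alpha\in\mathcal W_p(F)$.

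Taking $\alpha=x^Y$ for $x\in X_F$ shows that $x^Y=x^X$ is a Dirac mass. So $X_F=F$, and likewise $Y_F=F$. Hence $\Phi_F$ is trivial. ∎

**Lemma 7.2.** *If $E=\mathbb R^n$ with $c(h,h')=|h-h'|^2$, then $X=Y=E$.*

*Proof.* Embed $\mathcal W_2(\mathbb R^n)$ in $P$ through $X$-measures. By Proposition 2.2, $Y$ is a closed subset of $\mathcal W_2(\mathbb R^n)$. We establish two closure properties of $Y$.

*(i) If $y\in Y$ and $\varphi$ is convex with Lipschitz gradient, then $(\nabla\varphi)_\#y\in Y$.*

Put $T_t=(1-t)\,\mathrm{id}+t\nabla\varphi$. For small $\varepsilon>0$, the function $(1+\varepsilon)\varphi^*-\varepsilon|\cdot|^2/2$ is convex, and $T_{-\varepsilon}u$ is a subgradient of it at $T_1u$. So $(T_t)_\#y$, $-\varepsilon\le t\le1$, is a geodesic. Call its endpoints $\mu_0,\mu_1$. It passes through $y$ at a fraction $s\in(0,1)$ of its length.

For $a,b\in Y$ we have
$$c(a,b)\le\frac{c(a,y)}s+\frac{c(y,b)}{1-s},$$
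with equality only if $y$ lies at the fraction $s$ of a geodesic of $\mathcal W_2(\mathbb R^n)$ from $a$ to $b$. Integrate against $\mu_0^Y\otimes\mu_1^Y$. The right side gives $C(\mu_0,\mu_1)$, so equality holds almost everywhere. Since geodesics do not branch, $\mu_1^Y$ is a Dirac mass. This proves (i).

*(ii) The elements of $Y$ supported on a given line form a convex set of quantile functions.*

Two such elements $y_1,y_2$ have a unique midpoint $\mu$ in $\mathcal W_2(\mathbb R^n)$. Integrating $c(y_1,y_2)\le2c(y_1,b)+2c(b,y_2)$ against $\mu^Y$ gives equality. So $\mu^Y$ is concentrated on midpoints, and $\mu\in Y$. Since $Y$ is closed, (ii) follows.

Suppose now that some $y\in Y$ is not a Dirac mass on $\mathbb R^n$. Choose a unit vector $e$ and a number $k$ such that $\tau=y^X\{h:e\cdot h>k\}$ lies in $(0,1)$. Apply (i) to maps $h\mapsto\chi(e\cdot h)e$, where the $\chi$ are non-decreasing Lipschitz functions converging boundedly to $1_{(k,\infty)}$. In the limit,
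$$\sigma^e:=(1-\tau)\delta_0+\tau\delta_e\in Y.$$
Repeating this with $\sigma^e$ in place of $y$ gives $\sigma^{e'}\in Y$ for all unit vectors $e'$ with $e'\cdot e>0$. By closedness, this also holds for $e'\perp e$.

Let $\mu^X=(1-\tau')\delta_0+\tau'\delta_e$ with $\tau'\in(0,1)\setminus\{\tau\}$. We evaluate three kinds of non-negative $Y$-linear functions at $\mu$.

- For $e'\perp e$ we have $G_{\sigma^{e'}}(\mu)=0$. So $\mu^Y$-almost every element of $Y$ is supported on a line parallel to $e$.
- We have $G_{\sigma^e}(\mu)>0$. So $\mu^Y(Y\setminus E)>0$.
- Let $J(\nu)$ be the jump at $t=\tau$ of the derivative of $t\mapsto C((1-t)\delta_0+t\delta_e,\nu)$. By Lemma 2.1, with $X$ and $Y$ exchanged, $J$ is $Y$-linear. By (T3), $J(\mu)=0$, while $J>0$ on all translates of positive dilates of $\sigma^e$. So these form a $\mu^Y$-null set.

By (i), $Y$ is invariant under translations. Hence $Y$ contains two centred measures on $\mathbb Re$ with linearly independent quantile functions. It also contains $\delta_0$. By (ii), $Y$ contains a non-degenerate Euclidean triangle $\Delta$ of centred measures on $\mathbb Re$.

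Let $\nu\in P$ satisfy $\nu^Y(\Delta)=1$. Each $f_{z,z'}$ depends only on the barycentre, so it is constant on $\Delta$. By the symmetric form of Lemma 2.3(b), $\nu^X$ is supported in $E$. It is centred, since the $f_{z,z'}$ are linear for both structures. Also $G_{\sigma^{e'}}(\nu)=0$ for $e'\perp e$, so $\nu^X$ is supported on $\mathbb Re$.

Thus $\mathcal W_2(\Delta)$ embeds isometrically in $\mathcal W_2(\mathbb R)$, where midpoints are unique. But the uniform measures on the two pairs of opposite vertices of a square in $\Delta$ have more than one midpoint. This contradiction gives $Y=E$. By symmetry, $X=E$. ∎

**Proof of the Theorem.** Write $E=\mathbb R^n\times Z$ as in Proposition 6.2. If $n=0$, Lemma 7.1 with $F=E$ finishes the proof. So assume $n\ge1$.

Fix a leaf $L$, and let $\pi:E\to L$ be the coordinate projection. By Lemma 7.2 applied to $\Phi_L$, we have $X_L=Y_L=L$. By (1), if $\mu^X(E)=1$, then $\mu$ has a unique nearest point in $P_L$, and its $X$-measure is $\pi_\#\mu^X$.

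If $Z$ contains distinct points $z_0,z_1$, we shall use the test measures
$$\alpha_\pm=\tfrac12\big(\delta_{(\pm a,z_0)}+\delta_{(\mp a,z_1)}\big),\qquad0<4|a|^2<c_Z(z_0,z_1).$$
The transport cost between them is $4|a|^2$.

**Step 1: $X=Y=E$.** Let $y\in Y$. Since $C(y,\cdot)$ is $Y$-linear, its minimum on $P_L$ is attained at a point of $L$. So $\pi_\#y^X$ is a Dirac mass, and $y^X$ is supported in some $\{h\}\times Z$. The same holds for $x^Y$, $x\in X$. By Lemma 7.1, $X=Y=E$ unless $Z=\{z_0,z_1\}$ and some $\Phi_{\{h\}\times Z}$ is a flip.

In that case $V_Y$ contains $f_{(h,z_0),(h,z_1)}$, which does not depend on $h$. Every $x\in X$ has coordinates $(h,t)$ defined by
$$x^Y=\delta_h\otimes\big((1-t)\delta_{z_0}+t\delta_{z_1}\big).$$
Define $\mu_\pm$ by $\mu_\pm^Y=\alpha_\pm$. By Lemma 2.3(b), the measures $\mu_\pm^X$ are concentrated on $\{t=\frac12\}$, where the cost is $|h-h'|^2$.

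Compute $C((b,z_0),\mu_\pm)$ in both structures, for all $b\in\mathbb R^n$. This shows that $h$ has mean $0$ and second moment $|a|^2$ under $\mu_\pm^X$. The product coupling then gives $4|a|^2=C(\mu_+,\mu_-)\le2|a|^2$, a contradiction.

So $\Phi$ maps Dirac masses onto Dirac masses, and this defines the isometry $\psi$. From now on $X=Y=\mathbb R^n\times Z$, and $\Phi$ fixes all Dirac masses. The space $\mathcal A$ consists of the functions whose integrals $\Phi$ preserves. Since $\pi_\#$ is the nearest-point map onto $P_L$, it commutes with $\Phi$. If $Z$ is a point, (K) finishes the proof. Assume $|Z|\ge2$.

**Step 2: $\Phi_L=\Theta_R$ for some $R\in O(n)$.** By Proposition 6.2, $\mathcal A$ contains $|h|^2$ and the functions $c_Z(S,\cdot)$ for non-empty finite $S\subset Z$. Hence
$$\Phi\alpha_\pm=\tfrac12\sum_{i=0,1}\theta^i_\pm\otimes\delta_{z_i}$$
for probability measures $\theta^i_\pm$ on $\mathbb R^n$, and $\int|h|^2\,d\Phi\alpha_\pm=|a|^2$. Coupling independently within each of the two leaves gives
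$$4|a|^2\le\frac12\sum_i\iint|h-h'|^2\,d\theta^i_+\,d\theta^i_-=4|a|^2-\frac12\sum_i\iint|h+h'|^2\,d\theta^i_+\,d\theta^i_- .$$
So all $\theta_\pm^i$ are Dirac masses. Since $\Phi$ commutes with $\pi_\#$, the map $\Phi_L$ sends $\frac12(\delta_{-a}+\delta_a)$ to a two-point measure with equal weights. By (K), $\Phi_L=\Theta_R$.

**Step 3: $\Phi=\Theta_R$.** Apply the preceding sections to $\Phi'=\Theta_R^{-1}\circ\Phi$. Both $\Phi$ and $\Theta_R$ preserve the integrals of $|h|^2$ and of the functions $c_Z(S,\cdot)$. So, for $\Phi'$, the set $L$ is a face and every pair in $\{0\}\times Z$ is an edge.

Moreover, $\Phi'$ is the identity on $P_L$. For a pair $S\subset L$, apply Lemma 4.1 to the function $\min(1,c(S,\cdot))$ on $L$. It shows that $S$ is an edge for $\Phi'$.

The functions associated with these two families of edges separate the points of $X$. So the leaves for $\Phi'$ are points. By Proposition 6.2, all non-empty finite subsets of $X$ are faces for $\Phi'$. Since $\Phi'$ fixes all Dirac masses, Lemma 7.1 shows that $\Phi'$ is the identity. ∎
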